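\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CO}{{\mathcal O}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fhd}{\fh^\star}
\newcommand{\DC}{{\mathbb C}}
\newcommand{\DZ}{{\mathbb Z}}
\newcommand{\DQ}{{\mathbb Q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\hgt}{ht}
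\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Wak}{Wak}

\begin{document}

\title[Critical blocks of $\CO$]{The Combinatorics of Critical Blocks of Category $\CO$ over symmetrizable Kac-Moody Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every block of category $\CO$ over a symmetrizable Kac-Moody algebra is determined by its Kac-Kazhdan graph, in which each edge carries its direction, its multiplicity in the Jantzen sum formula and its type, real or imaginary. The block may meet the critical hyperplanes, it need not contain a dominant or an antidominant weight, and stabilizers may be infinite. As an application we obtain equivalences between unrestricted blocks at the critical level of different affine algebras.
\end{abstract}

\maketitle

\section{Introduction}

Soergel \cite{Soe} proved that a block of category $\CO$ over a semisimple Lie algebra is determined by its integral Weyl group together with the stabilizer of a dominant weight. Fiebig \cite[Theorem 4.1]{Fie2} extended this to symmetrizable Kac-Moody algebras under three assumptions: the block avoids the critical hyperplanes, it contains a dominant or an antidominant weight, and the stabilizer of that weight is finite. In this article we remove all three.

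The first assumption is the serious one. For an affine algebra it excludes a single level, but in indefinite type it can exclude every block that contains an integrable module. For $E_{10}$ and any dominant integral $\lambda$, for instance, $-2(\lambda+\rho)$ is a positive imaginary root, and it links $\lambda$ to $-\lambda-2\rho$.

Let us describe the result. We write $M(\nu)$ and $L(\nu)$ for the Verma module and the simple module of highest weight $\nu-\rho$. If $(\nu,\nu)=(\mu,\mu)$, put
$$
m(\nu,\mu)=\sum_{n\ge1,\ \beta\in\Delta_+,\ n\beta=\nu-\mu}\mult\beta ,
$$
and call $(\nu,\mu)$ an \emph{edge} if this number is positive. The edge is real or imaginary according to the roots in the sum. By \cite{KK}, $m(\nu,\mu)$ is the coefficient of $M(\mu)$ in the Jantzen sum formula for $M(\nu)$, and the blocks $\CO_\Lambda$ correspond to the connected components $\Lambda$ of this graph. Our main result (Theorem \ref{main}) is that two blocks are equivalent as soon as their graphs admit an isomorphism which preserves the numbers $m$, the types of the edges and, up to a linear isomorphism $\iota$, their directions.

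In Fiebig's situation all edges are real with $m=1$, and the graph is a parabolic Bruhat graph of the integral Weyl group. The map $\iota$ does not appear in his statement. His proof, however, passes through the center of the deformed block, which is defined by congruences modulo the roots, and we have made this dependence an explicit hypothesis. In his situation $\iota$ exists automatically if the simple integral roots are linearly independent and have the same angles on both sides, in particular for finite integral Weyl groups. The closest earlier work on the structure of critical blocks concerns affine algebras, where the restricted category and certain subquotients were studied in \cite{AF,Fie3}.

The proof in \cite{Fie2} builds projective objects by translation functors and describes them as modules over the center. Neither tool is at hand for a critical block. We keep only the reduction to prime ideals of height one in a deformation ring, which goes back to \cite{AJS}. At these primes the two blocks are equivalent in many ways, and the problem is to choose equivalences that glue to an exact functor. We do this for one interval $[\mu,\nu]$ at a time, using two facts.
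\begin{list}{}{}
\item[(A)] For each simple integral reflection there is an exact self-adjoint functor $\theta$ on deformed Verma flags, also in critical blocks (Proposition \ref{theta}). It reduces the problem to antidominant $\nu-\mu$.
\item[(B)] If $\nu-\mu$ is an antidominant imaginary root, then $\Ext^1$ and $\Ext^2$ between the two deformed Verma modules are free over the ring of the corresponding hyperplane (Theorem \ref{free}). This allows us to adjust the equivalence along the edge $(\nu,\mu)$.
\end{list}

The construction in (A) uses the complex powers of \cite{MFF,Mat} and is a deformed variant of Enright's completion. Equivalences attached to non-integral reflections appear in \cite{KT}. For (B) we combine an inequality of Kac from the theory of quivers \cite{Kac1} with a change of polarization in Kostant's Dirac operator \cite{Kos}, as in semi-infinite cohomology. For isotropic roots we rely on Wakimoto modules and the Feigin-Frenkel center \cite{Fre,Sz}.

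As an application we show that a block at the critical level of an untwisted affine algebra depends only on the rank, the finite integral root system and the values of a weight on its coroots (Theorem \ref{affine}).

\section{Preliminaries}

Let $\fg=\fn^-\oplus\fh\oplus\fn^+$ be a symmetrizable Kac-Moody algebra with simple roots $\alpha_i$, Chevalley generators $e_i,f_i$, root lattice $Q\supset Q_+$ and Weyl group $\CW$.

\subsection{Imaginary roots}\label{imag}
We refer to \cite[Chapters 3--5]{Kac2}. Let $\CK$ be the set of non-zero $\beta\in Q_+$ with connected support and $(\beta,\alpha_i)\le0$ for all $i$. It represents the $\CW$-orbits of positive imaginary roots. Let $\beta\in\CK$ have support $J$. Its stabilizer is $\CW_\beta\times\CW_\beta^\perp$, where $\CW_\beta$ is generated by the $s_i$ with $i\in J$ and $(\beta,\alpha_i)=0$, and $\CW_\beta^\perp$ by the $s_i$ orthogonal to $J$. If $(\beta,\beta)<0$, then $\CW_\beta$ is finite. Otherwise $J$ is affine and $\CW_\beta$ is its Weyl group. Let $U_\beta$ be the span of the $\alpha_j$, $j\in J$, and put $U_{w\beta}=wU_\beta$ for $w\in\CW$.

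\subsection{The graph of a block}
Fix a component $\Lambda$. Let $\preceq$ be the order generated by $\mu\prec\nu$ for all edges $(\nu,\mu)$. Intervals and convexity refer to this order. Let $\langle\Lambda\rangle\subset\fhd$ be the span of the differences of elements of $\Lambda$, and $\Delta(\Lambda)$ the set of real roots parallel to an edge.

An integral real root either lies in $\Delta(\Lambda)$ or is orthogonal to all of $\Lambda$. So $\Delta(\Lambda)$ is a union of components of the integral root system. It has a set $\Pi(\Lambda)$ of simple roots, whose reflections generate a Coxeter group $\CW(\Lambda)$ acting faithfully on $\langle\Lambda\rangle$ (cp.\ \cite{KT}). We call $\beta\in Q_+$ \emph{antidominant} if $(\beta,\alpha)\le 0$ for all $\alpha\in\Pi(\Lambda)$. Then $\beta$ has minimal height in its $\CW(\Lambda)$-orbit, and its stabilizer in $\CW(\Lambda)$ is generated by simple reflections.

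Let $s=s_\alpha$ with $\alpha\in\Pi(\Lambda)$, and write $\{\nu,s\nu\}=\{\nu_-\preceq\nu_+\}$. Since $s$ permutes the oriented edges that are not parallel to $\alpha$,
\begin{equation}\label{lift}
\mu\preceq\nu\quad\text{implies}\quad\mu_-\preceq\nu_-\text{ and }\mu_+\preceq\nu_+ .
\end{equation}
In particular $[\mu_-,\nu_+]$ is $s$-stable.

\subsection{Deformed Verma flags}\label{flags}
Let $Y\supset\fhd$ be a finite dimensional vector space and $R=\widehat S(Y)$ its completed symmetric algebra, with maximal ideal $\fm$ and fraction field $K$. Write $h_\gamma$ for $\gamma\in\fhd$ viewed in $R$, and define $\tau\in\fhd\otimes R$ by $(\tau,\gamma)=h_\gamma$. For a local $R$-algebra $T$ we use the deformed category $\CO_T$, its blocks and its truncated projective objects as in \cite{Fie1,Fie2}. The Verma module $M_T(\nu)$ has highest weight $\nu+\tau-\rho$. We label all weights with this shift, so its generator $v_\nu$ has weight $\nu$.

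Let $T$ be $R$ or a localization of $R$. For $I\subset\Lambda$ let $\CM_T(I)$ be the category of modules with a finite flag by the $M_T(\nu)$, $\nu\in I$. There are no non-zero homomorphisms between distinct Verma modules, and $\Ext^1(M_T(\mu),M_T(\nu))$ is a finitely generated torsion module that vanishes unless $\mu\prec\nu$. So for each upper set $\Omega$ an object $X$ has a canonical submodule $X_\Omega$, which collects the Verma factors in $\Omega$. For finite convex $I$, $\CM_T(I)$ consists of the standardly filtered objects of a highest weight category over $T$ \cite[Section 4]{Rou}. We write $P^I(\nu)$ and $N^I(\nu)$ for its indecomposable projective and tilting objects. Both contain $M_T(\nu)$ once. The other factors are larger in the first case and smaller in the second.

Suppose that the differences of elements of $I$ are supported on a set $J$ of simple roots. Parabolic induction then identifies $\CM_T(I)$ with the corresponding category for the Levi subalgebra. The latter depends only on the values $(\nu+\tau,\alpha_j)$, $j\in J$. We call this \emph{Levi reduction}.

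Let $\fp\subset R$ be a prime of height one. Over $R_\fp$ the linkage is generated by the edges with $h_{\nu-\mu}\in\fp$. A linkage class with more than one element will be called a \emph{line}. Since $\Lambda$ lies on a quadric, a line either has two points or is of the form $\nu+\DZ\delta$ with a primitive isotropic root $\delta$. The category $\CM_{R_\fp}(\Lambda)$ is the direct sum of the categories of these lines and of split categories for the remaining points.

\subsection{Marked equivalences}
For a finite dimensional $\Lambda$-graded $K$-vector space $V$ put $M(V)=\bigoplus M_K(\nu)\otimes V_\nu$. A \emph{form} of $V$ is a submodule $X\subset M(V)$ that lies in $\CM_T(\Lambda)$ and spans $M(V)$. Every object of $\CM_T(\Lambda)$ is a form. A form over $R$ is the intersection of its localizations at the primes of height one.

Consider two such categories with identified index sets. A \emph{marked equivalence} is an exact $T$-linear equivalence together with identifications of the images of the Verma modules with the corresponding Verma modules. Over $K$ it is canonically the identity on the spaces $V$, so we regard it as a map from forms to forms. Equality of marked equivalences is meant in this sense. Marked equivalences are Morita equivalences on finite convex sets, so they admit base change. Over a discrete valuation ring, forms and marked equivalences are unchanged by completion.

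\subsection{The corner of an interval}\label{corner}
In the category of weight modules, $\Ext^\bullet(M_T(\mu),M_T(\nu))$ is the cohomology of the finite free complex
$$
C^\bullet=\bigl(M_T(\nu)\otimes{\textstyle\bigwedge^\bullet}\fn^-\bigr)_\mu
$$
with the differential $d$ of $\fn^+$-cohomology. Let $\partial$ be the differential of $\fn^-$-homology. With suitable signs, Kostant's formula says that in weight $\eta$
\begin{equation}\label{kostant}
(d+\partial)^2=\tfrac12\bigl((\nu+\tau,\nu+\tau)-(\eta+\tau,\eta+\tau)\bigr).
\end{equation}
See \cite[Section 3.4]{Kum} for integrable modules; the case of Verma modules follows by Zariski density. Hence $h_{\nu-\mu}$ is homotopic to zero on $C^\bullet$ for $\mu,\nu\in\Lambda$.

Let $I=[\mu,\nu]$ with $\mu\ne\nu$, and $I^\circ=I\setminus\{\mu,\nu\}$. Let $P=P^{I\setminus\nu}(\mu)$ and let $P^\circ$ be the kernel of $P\to M_T(\mu)$. Denote by $E$, $F$, $G$ the values of $\Ext^1(\cdot,M_T(\nu))$ on $M_T(\mu)$, $P$, $P^\circ$. There is an exact sequence
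$$
0\to E\to F\to G\to\Ext^2(M_T(\mu),M_T(\nu)).
$$
Let $F_0\subset F$ consist of the classes pulled back along maps from $P$ to objects of $\CM_T(I^\circ)$, and put $\bar E=F/F_0$.

\begin{lemma}\label{Ebar}
$\bar E$ is the cokernel of the transpose of $d\colon C^0\to C^1$.
\end{lemma}
\begin{proof}
Let $M^\vee$ be the contragredient dual of $M=M_T(\nu)$. Both $\Hom$ and $\Ext^1$ from $\CM_T(I\setminus\nu)$ to $M^\vee$ vanish, so $F=\Hom(P,M^\vee/M)$. Consider the category of modules $Z$ whose simple subquotients have parameters $\prec\nu$. It contains $M^\vee/M$, and the projective objects of $\CM_T(I\setminus\nu)$ are projective in it. Hence the quotient of $\Hom(P,Z)$ by the maps factoring through $\CM_T(I^\circ)$ is right exact in $Z$. This quotient maps naturally to $H_0(\fn^-,Z)_\mu$, because $H_0(\fn^-,P)_\mu=T$. If $Z$ has a Verma flag, both sides are the multiplicity space of $M_T(\mu)$. So the map is always bijective, and $\bar E=H_0(\fn^-,M^\vee/M)_\mu=H_0(\fn^-,M^\vee)_\mu$.
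\end{proof}

\section{Reflection functors and the subgeneric cases}

\subsection{Complex powers}
Let $f=f_i$ and let $X_f$ denote Ore localization. For $z\in T$ the formula $f^zuf^{-z}=\sum_k\binom zk(\ad f)^k(u)f^{-k}$ defines an automorphism of $U(\fg)_f\otimes T$ \cite{Mat}. So a module $N$ on which $f$ is invertible has a twist $f^zN$, with $u\cdot f^zn=f^z(f^{-z}uf^z)n$. It depends only on $z$ modulo $\DZ$.

For $z=\langle\nu+\tau,\alpha_i^\vee\rangle$ the vector $f^zv_\nu$ is singular. It identifies $f^zM_T(\nu)_f$ with the localized Verma module with parameters $(s_i\nu,s_i\tau)$. Let $s_iV$ be $V$ regraded by $s_i\Lambda$. For a lattice $X\subset M(V)$ with $X=X_f\cap M(V)$, for example a form, put
$$
\sigma_iX=f^zX_f\cap M(s_iV).
$$
Then $(\sigma_iX)_f=f^zX_f$ and $\sigma_i^2X=X$, and $\sigma_i$ maps Verma modules to Verma modules. It commutes with localization in $T$ and with restriction to Levi subalgebras containing $f$.

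\begin{lemma}\label{sigma}
If $z$ is not an integer in the residue field of $T$, then $\sigma_i$ is a marked equivalence. If the analogous condition holds for all real roots, then the $\sigma_i$ satisfy the relations of $\CW$.
\end{lemma}
\begin{proof}
Under the first assumption $X=\DC[f]\otimes\ker e_i$, and $X\mapsto\ker e_i$ is exact. The module $\sigma_iX$ is freely generated over $\DC[f]$ by the image of $\ker e_i$ under the map $Z_i$ that multiplies a vector of weight $\eta$ by $f^{\langle\eta+\tau,\alpha_i^\vee\rangle}$. This proves the first claim.

For the braid relations we argue as in \cite{EV}. Let $\fl$ be a Levi subalgebra of finite type with simple roots $\alpha_i,\alpha_j$. By assumption $X$ is a direct sum of Verma modules over $\fl$. So it suffices to check the relation for $Z_i,Z_j$ on the $\fl$-singular vectors of weight $\lambda-\gamma$ in $M(\lambda)$, where it is a rational identity in $\lambda$. If $\lambda$ takes large integer values on $\alpha_i^\vee$ and $\alpha_j^\vee$, all exponents are positive integers and the relation follows from Verma's identities between monomials in $f_i,f_j$. These $\lambda$ are Zariski dense.
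\end{proof}

If $\alpha_i$ is not integral for $\Lambda$, we may therefore replace $(\Lambda,\tau)$ by $(s_i\Lambda,s_i\tau)$. This changes the embedding $\fhd\subset Y$, but neither the graph nor the category. We call it \emph{moving} the block. By induction on the height we can move a given element of $\Pi(\Lambda)$ to a simple root. In the same way, an antidominant difference $\nu-\mu$ with $\mu\prec\nu$ can be moved until $(\nu-\mu,\alpha_i)\le0$ for all $i$.

\subsection{Crossing an integral wall}
Let $\alpha\in\Pi(\Lambda)$, and suppose that $s=s_\alpha$ extends to a reflection of $Y$. After moving we have $\alpha=\alpha_i$. Put $x=\langle\tau,\alpha^\vee\rangle$. On $R$ we have $s(x)=-x$ and $s\equiv1$ modulo $x$. Let $N^s$ be $f^xN$ with the action of $R$ twisted by $s$, and write $n^s=f^xn$. The twist turns $s\tau$ back into $\tau$, and $n\mapsto n^s$ is a homomorphism modulo $x$. Let $\sigma$ be $\sigma_i$ followed by the same twist. Define
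\begin{align*}
BN&=\{(m,n^s)\in N\oplus N^s\mid m\equiv n \bmod xN\},\\
\theta X&=B(X_f)\cap(X\oplus\sigma X).
\end{align*}
Then $(\theta X)_f=B(X_f)$, and exchanging the summands gives $\sigma\theta X\cong\theta X$.

If $a=\langle\nu_+,\alpha^\vee\rangle>0$, let $j\colon M_R(\nu_-)/x\to M_R(\nu_+)/x$ be given by $f^a$. Directly from the definition,
\begin{equation}\label{P0}
\theta M_R(\nu_\pm)=P_0:=\{(m,n)\in M_R(\nu_+)\oplus M_R(\nu_-)\mid m\equiv j(n)\}.
\end{equation}
If $X=P_0$, or if $X=M_R(\nu)$ with $s\nu=\nu$, then
\begin{equation}\label{thetaP0}
\sigma X=X,\qquad\theta X=\{(m,n)\in X\oplus X\mid m\equiv n\bmod xX\}.
\end{equation}
This is clear in the second case. In the first it holds because the exchange $(m,n^s)\mapsto(n,m^s)$ is the identity modulo $xBN$: for $m-n=xk$ the difference is $x(k,k^s)$.

\begin{proposition}\label{theta}
$\theta$ is an exact self-adjoint endofunctor of $\CM_R(\Lambda)$. It preserves the projective objects and the tilting objects of $\CM_R(I)$ for every finite, convex, $s$-stable $I$.
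\end{proposition}
\begin{proof}
Let $N,N_1$ be torsion free. A map $N\to BN_1$ is a pair $u\colon N\to N_1$, $v\colon N\to N_1^s$ of maps that agree modulo $x$. The formula $(m,n^s)\mapsto x^{-1}(u(m)-v(n)^s)$ identifies these pairs naturally with the maps $BN\to N_1$. As $X$ is the locally $e_i$-nilpotent part of $X_f$, localization is fully faithful on our lattices. So $\theta$ is self-adjoint.

Clearly $B$ is exact and $\theta$ is left exact. For right exactness we restrict to the Levi subalgebra of $\alpha$ and to one of its blocks $\{\eta_-,\eta_+\}$. In sufficiently low weights $\theta X$ agrees with $B(X_f)$, so $\theta$ is exact there. If $\eta_-\ne\eta_+$, the weight space $(\theta X)_{\eta_+}=\Hom(\theta M_R(\eta_+),X)$ is exact in $X$, because \eqref{P0} is the antidominant projective object in rank one. These weight spaces detect all simple objects of the block, so $\theta$ is exact. By \eqref{P0} and \eqref{thetaP0} it preserves $\CM_R(I)$, and the last claim follows.
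\end{proof}

\subsection{Lines with two points}
Let $\ell$ be a line for $\fp=(h)$, let $T=R_\fp$ and let $\kappa$ be its residue field. Suppose first that $\ell=\{\mu\prec\nu\}$. By \eqref{kostant},
$$
E=\Ext^1(M_T(\mu),M_T(\nu))\cong\Hom(M_\kappa(\mu),M_\kappa(\nu)).
$$
The Casimir element acts on $M_T(\nu)^\vee/M_T(\nu)$ by the scalars of both $\nu$ and $\mu$, so this module is killed by $h$. The Jantzen filtration thus has one step, and the sum formula gives $\dim E=m(\nu,\mu)$.

An object of $\CM_T(\ell)$ is a pair of free multiplicity spaces together with a matrix with entries in $E$. Hence the marked equivalences between two such categories are the linear isomorphisms between their spaces $E$. A basis of $\Hom(M_\kappa(\mu),M_\kappa(\nu))$ will be called a \emph{frame} of $\ell$. The frames form a torsor under $\CG_\ell=\mathrm{GL}_{m(\nu,\mu)}(\kappa)$.

\subsection{Isotropic lines}
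Now let $\ell=\nu+\DZ\delta$ and $h=h_\delta$. We may complete $T$. Let $A$ be the $T$-algebra with generators $a_r^\pm$ of degree $\pm d_r$, with $[a_r^+,a_r^-]=h$ and all other commutators zero, where $d_r=k$ for exactly $\mult(k\delta)$ indices $r$. Let $S^\pm_k$ be the space of complex polynomials of degree $\pm k$ in the $a_r^\pm$. Let $\widehat A$ be the completion that allows, in each degree, infinite sums of monomials with the $a_r^+$ on the right.

Let $\CH$ be the category of graded $A$-modules with a finite flag by shifted Fock modules. The notions of Section 2 apply to it with index set $\DZ$. Let $\CG=\CG_\ell$ be the group of marked autoequivalences of $\CH$ that commute with the shift. Let $\CG_k$ be the subgroup acting trivially on segments of length $<k$, so that $\CG=\CG_1=\varprojlim\CG/\CG_k$.

The vacuum pairing $\langle\cdot,\cdot\rangle\colon S_k^+\times S_k^-\to T$ is divisible by $h$. On monomials it is divisible by $h^2$ unless both are generators. For the segment $[0,k]$ we have
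$$
F=\Hom(S_k^+,T)/\langle\cdot,S_k^-\otimes T\rangle,\qquad \bar E=F/hF,\qquad E=S_k^-\otimes\kappa .
$$
Here an extension corresponds to the functional $y\mapsto yu$, where $u$ lifts the generator of $P$, and $E$ is embedded by $h^{-1}\langle\cdot,\cdot\rangle$. Thus $\Hom(\bar E,E)=\fa_k\otimes\kappa$ with $\fa_k=S_k^-\otimes S_k^+$. This is an algebra of endomorphisms of $F$. It is the sum of a matrix algebra, spanned by the bilinear monomials, and of a nilpotent ideal, spanned by the others.

\begin{lemma}\label{heis}
\begin{enumerate}
\item An element of $\CG$ induces an automorphism of the commutative algebra $\widehat A/h$ and is determined by it.
\item The action on $F$ identifies $\CG_k/\CG_{k+1}$ with the group of invertible elements $1+\xi$, $\xi\in\fa_k\otimes\kappa$. These elements have lifts to $\CG_k$ that are compatible with automorphisms and extensions of $\kappa$.
\end{enumerate}
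\end{lemma}
\begin{proof}
(1) is the usual argument for formal Weyl algebras. Choose compatible generators in the images of the truncated projective objects. This shows that the equivalence is the twist by a continuous graded automorphism $\varphi$ of $\widehat A$, unique up to inner ones. If $\varphi\equiv1$ modulo $h$, then $\log\varphi$ is a derivation divisible by $h$. Since $\ad a_r^\pm=\pm h\,\partial/\partial a_r^\mp$, the Poincar\'e lemma gives $\log\varphi=\ad y$ with $y$ of degree zero and without constant term. So $\varphi$ is inner. The marking can then differ from that of the identity only by a scalar independent of the shift, which does not affect forms.

(2) An element of $\CG_k$ acts trivially on $F_0$ and on $G$, hence on $F$ by some $1+\xi$. If $\xi=0$, it fixes all projective objects of the segment and lies in $\CG_{k+1}$. Bilinear $\xi$ are realized by linear changes of the generators of degree $\pm k$.

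Let $y\in\fa_k\otimes T$ have no bilinear terms. The derivation $h^{-1}\ad y$ raises the filtration in which the $a_r^\pm$ count one and $h$ counts two, so it has an exponential. Modulo $h$ this exponential depends only on $y$ modulo $h$. On a module of the segment $[0,k]$, the element $y$ acts by zero in positive degrees. So the twist lies in $\CG_k$, and it replaces $u$ by $\exp(-y/h)u$. It therefore acts on $F$ by the exponential of $-y$, taken in the algebra $\fa_k\otimes\kappa$. Every invertible $1+\xi$ is uniquely a product of elements of these two kinds.
\end{proof}

Suppose $\delta\in\CK$. By Levi reduction we may take $\fg$ affine, and the shift by $\delta$ acts on $\CM_T(\ell)$. A \emph{frame} of $\ell$ is a marked equivalence $\CM_T(\ell)\to\CH$ that commutes with the shift. For general $\delta$ we transport this notion by Lemma \ref{sigma}.

Realize $\fg$ by a simple Lie algebra $\dot\fg$ and a diagram automorphism. We use the following results of Feigin and Frenkel \cite{Fre}, and of Szczesny \cite{Sz} for twisted modules.
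\begin{list}{}{}
\item[(W1)] The free field homomorphism is polynomial in the level. It gives an exact functor $\Wak\colon N\mapsto\mathsf M\otimes N$ from graded $A$-modules that are bounded above to $\fg$-modules, where $\mathsf M$ is a fixed Fock space. For suitable zero modes $b_0$ of the Heisenberg field $b(z)$, the Fock modules go to modules with the characters of the $M_T(\nu)$, $\nu\in\ell$.
\item[(W2)] For $h=0$ and generic $b_0$, the module $\Wak(\kappa)$ is simple.
\item[(W3)] For $h=0$ the modes of the center of the vacuum vertex algebra act naturally on smooth modules and commute with $[\fg,\fg]$. On $\Wak(N)$ they act on the factor $N$. The generators act as $p_i(b(z))$ plus differential polynomials of lower polynomial degree, where the $p_i$ are basic invariants of the Weyl group of $\dot\fg$.
\end{list}

\begin{lemma}\label{wak}
$\Wak$ is the inverse of a frame. For a translation $t$ in the affine Weyl group, $\sigma_t$ carries this frame to the corresponding frame for $(t\ell,t\tau)$.
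\end{lemma}
\begin{proof}
Over $\kappa$ the element $b_0$ is generic, hence regular in $\dot\fg$, so the $dp_i(b_0)$ are independent. The linear part of the $n$-th mode in (W3) is $dp_i(b_0)b_n$ up to terms of lower degree in $b_0$. So the central modes with $n\ne0$ generate $\widehat A/h$ topologically.

Let $N$ be a Fock module or an indecomposable truncated projective object, with generator $u$. Modulo $h$, the submodule of $\Wak(N)$ generated by $1\otimes u$ is stable under the central modes. It therefore contains $1\otimes N$, and by (W2) it is everything. Moreover, the modes with $n\neq0$ kill each simple quotient, so $\Wak(N)$ has simple top. Comparing characters, we see that Fock modules go to Verma modules. Thus the composition multiplicities agree on both sides, and by BGG reciprocity $\Wak$ maps projective covers to projective covers. The maps between their $\Hom$-spaces are injective modulo $h$ and the ranks agree. This proves the first claim.

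Each $\sigma_i$ commutes with each central mode $c$, since the identity $c(f^zn)=f^zc(n)$ is polynomial in $z$ and holds for integers. A translation does not change $b_0$ modulo $h$. So $\Wak^{-1}\sigma_t\Wak\in\CG$ acts trivially on $\widehat A/h$, and Lemma \ref{heis} applies.
\end{proof}

\subsection{Invariant frames}
For $\beta\in\CK$ with support $J$, let $\fh_J$ be the span of the coroots of $J$ and
$$
H_\beta=\{\lambda\in\fh_J^\star\mid2(\lambda,\beta)=(\beta,\beta)\}.
$$
The group $\CW_\beta$ acts on $H_\beta$ as a finite reflection group. The kernel of the action is trivial if $(\beta,\beta)<0$ and consists of the translations otherwise.

\begin{proposition}\label{frames}
One can choose frames for all lines, simultaneously for all $\Lambda$ and all embeddings $\fhd\subset Y$, that are compatible with Levi reduction, with injective linear maps of $Y$, and with $\sigma_i$ whenever $\alpha_i$ is not parallel to the line.
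\end{proposition}
\begin{proof}
For a real line we take the homomorphism $v_\mu\mapsto uv_\nu$ for which $u$ becomes a monomial in the $f_i$, with coefficient one, in the abelianization of $U(\fn^-)$. As $\sigma_i$ multiplies $u$ on both sides by powers of $f_i$, it preserves this condition. Existence follows by induction on the height.

Let $\beta\in\CK$. By Levi reduction, every line containing an edge with difference $\beta$ arises by base change from a universal one, defined over the local ring of $\DC[\fh_J^\star]$ at $H_\beta$. By Lemma \ref{sigma}, $\CW_\beta$ acts semilinearly on the frames of the universal line. By Lemmas \ref{heis} and \ref{wak}, translations act trivially. What remains is a finite Galois action on $\DC(H_\beta)$. Hilbert's Theorem 90, applied to $\mathrm{GL}_m$ or successively to the groups $\CG_k/\CG_{k+1}$, provides an invariant frame. In the isotropic case we use the same frame for all multiples of $\delta$.

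The group $\CW_\beta^\perp$ acts trivially after Levi reduction, since its $f_i$ commute with the derived Levi subalgebra. So the frames are invariant under the stabilizer of $\beta$, and Lemma \ref{sigma} extends them to all imaginary lines. Compatibility with Levi reduction holds because an imaginary root can be brought into $\CK$ by reflections from its support.
\end{proof}

We fix these frames from now on.

\section{Extensions along antidominant roots}

\begin{theorem}\label{free}
Let $(\nu,\mu)$ be an edge with $\beta=\nu-\mu\in\CK$, and let $h=h_\beta$. Over $T=R$, the modules $E$, $\bar E$ and $\Ext^2(M_R(\mu),M_R(\nu))$ are free over $R/h$, and the first two have the same rank.
\end{theorem}
\begin{proof}
We first compute the cohomology of $C^\bullet$ for $T=\DC$. Put $c(\eta)=\frac12((\nu,\nu)-(\eta,\eta))$.

\emph{Step 1: a separating functional.} Let $0\le\gamma\le\beta$ in $Q_+$, and write $\beta=\sum n_i\alpha_i$, $\gamma=\sum t_in_i\alpha_i$. Kac's identity
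$$
(\gamma,\beta-\gamma)=\sum_i n_i(\beta,\alpha_i)t_i(1-t_i)+\frac12\sum_{i\ne j}n_in_j(\alpha_i,\alpha_j)(t_i-t_j)^2
$$
shows that $(\gamma,\beta-\gamma)<0$ for $\gamma\notin\DQ\beta$. Now $c(\mu+\gamma)=0$ is equivalent to $(\nu+\mu,\gamma)=(\gamma,\beta-\gamma)$. Perturbing $\operatorname{Re}(\nu+\mu,\cdot)$, we find a real functional $\phi$ on $Q$ with kernel $Q\cap\DQ\beta$ such that
\begin{equation}\label{side}
c(\mu+\gamma)\ne0\quad\text{if }0\le\gamma\le\beta\text{ and }\phi(\gamma)>0 .
\end{equation}

\emph{Step 2: polarizations.} Given a real functional $\psi$, assign to an exterior factor of weight $-\gamma$ the sign of $\psi(\gamma)$. Let $p$ be the number of factors of sign $+$ minus the number of sign $-$, and let $q$ be the number of sign $0$. A term of $d+\partial$ inserts a factor, removes one, splits one into two or merges two into one. Going through the possible signs, we find
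$$
d+\partial=d_1+\partial_1+d_2+\partial_2,
$$
with summands of bidegrees $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$. The terms of $d_1$ are
\begin{gather*}
\emptyset\to(+),\quad(+)\to(+,+),\quad(-)\to(+,-),\\
(-)\to\emptyset,\quad(-,-)\to(-),\quad(+,-)\to(+),
\end{gather*}
and those of $\partial_1$ are their reverses. By \eqref{kostant} the four operators have square zero, and operators with different indices anticommute. The operators $\square_i=d_i\partial_i+\partial_id_i$ satisfy $\square_1+\square_2=c(\eta)$ in weight $\eta$.

Write $M(\nu)\otimes\bigwedge\fn^-=N\otimes\bigwedge\fl^-$, where $\fl^\pm\subset\fn^\pm$ is the part of sign $0$. Then $\square_1$ acts only on $N$. We claim that each eigenvalue of $\square_2$ in weight $\eta$ and degree $q>0$ has the form
\begin{equation}\label{eigen}
c(\eta)-c(\eta+\gamma),\qquad 0<\gamma\le\nu-\eta,\quad\psi(\gamma)=0 .
\end{equation}
Indeed, the eigenvalues on $N_{\eta+\gamma}\otimes(\bigwedge\fl^-)_{-\gamma}$ are $c(\eta)-c(\eta+\gamma)+\varepsilon$, where $\varepsilon$ is an eigenvalue of $\square_2=\partial_2d_2$ on $N_{\eta+\gamma}$. If $\varepsilon\neq0$, it also occurs in degree $q=1$. The claim follows by descending induction on $\eta$.

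\emph{Step 3: crossing walls.} Take $\psi=(1-t)\hgt-t\phi$ for $0\le t\le1$. For $t=0$ we have $d_1=d$, and the complex $(C,d_1)$ changes at only finitely many $t$. Let $t<1$ be one of them. The complexes just before and just after $t$ are $(C,d_1+d_2)$ and $(C,d_1+\partial_2)$, graded by $p+q$ and $p-q$. Both are acyclic on the summand where $\square_2$ is invertible. Non-zero elements of $Q_+\cap\ker\psi$ have $\phi>0$. So by \eqref{side} and \eqref{eigen}, the generalized kernel of $\square_2$ lies in degree $q=0$, where the two complexes coincide. Hence $(C,d)$ has the same cohomology as $(C,d_1+d_2)$ for $\psi=-\phi$.

\emph{Step 4: the last wall.} Let $\psi=-\phi$, so that $\fl^+$ is the sum of the root spaces on the ray through $\beta$. Filter $(C,d_1)$ by the total height of the factors of sign $+$. The associated graded complex is the tensor product of three pieces: $\bigwedge\fl^-$, the cochain complex of the part of $\fn^+$ of sign $+$, and the chain complex of the part of $\fn^-$ of sign $-$ with coefficients in $M(\nu)$. The last algebra acts freely on $M(\nu)$, so only factors of sign $+$ or $0$ remain in the cohomology. Since $\psi(\beta)=0$, only those of sign $0$ remain. Thus $H(C,d_1)$ lies in degree $p=0$, and in degree $q$ it has dimension
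$$
b_q=\dim\bigl(U(\fl^-)\otimes{\textstyle\bigwedge^q}\fl^-\bigr)_{-\beta}.
$$
The operator $d_2$ is the cochain differential of $\fl^+$ plus terms that insert one factor and act on $N$. So $d_2^2=0$ says that $N$ is an $\fl^+$-module, and we obtain
$$
H^q(C,d)\cong H^q\bigl(\fl^+,H(N,d_1)\bigr)_\mu,\qquad\dim H^q(C,d)\le b_q .
$$

\emph{Step 5: deformation.} Now let $T=R$, and replace $C^\bullet$ by a minimal complex. If $(\beta,\beta)<0$, then $\fl^+$ is a free Lie algebra \cite[Corollary 11.12]{Kac2}. So the complex has two terms and $\Ext^2=0$. The module $E$ has projective dimension one and is killed by $h$, hence it is free over the regular ring $R/h$. The differential is therefore $h$ times an invertible matrix.

If $\beta$ is isotropic, Lemma \ref{wak} shows that the bounds $b_0$ and $b_1$ are attained at the generic point of $H_\beta$. By semicontinuity they are attained everywhere. So the first two differentials of the minimal complex are divisible by $h$. As $h$ is homotopic to zero, the first is $h$ times a split injection. Split it off and repeat the argument. The complex becomes a sum of copies of $R\stackrel h\to R$ and of a complex in degrees $\ge2$. The latter has no cohomology in degree $2$, as that would be a torsion submodule of a free module. In both cases the theorem follows, using Lemma \ref{Ebar}.
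\end{proof}

The frame identifies $E$ with a lattice in $\kappa^r$, where $r$ is its rank.

\begin{lemma}\label{fibre}
In this situation let $w\in\CW$ extend to $Y$, with $w\beta=\beta$ and $w\nu-\nu\perp U_\beta$. Then the action of $w$ on the coordinates in $\kappa^r$ preserves $E$ and is trivial on $E/\fm E$.
\end{lemma}
\begin{proof}
By the last proof the spaces $\Hom(M(\lambda-\beta),M(\lambda))\subset U(\fn^-)$ form a vector bundle on $H_\beta$, whose base change to $R/h$ is $E$. A generator $s_i$ of $\CW_\beta$ acts on this bundle by $u\mapsto f_i^zuf_i^{-z}$ with $z=\langle\lambda,\alpha_i^\vee\rangle$. The frame is an invariant rational trivialization, and translations act trivially. By the formula, each simple reflection acts trivially on the fibres over its fixed points, and hence so does each reflection. Finally, $w$ fixes the image of $\nu$ in $H_\beta$, and stabilizers in a finite reflection group are generated by reflections.
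\end{proof}

\section{The combinatorics of category $\CO$}

\begin{theorem}\label{main}
Let $\CO_\Lambda$ and $\CO'_{\Lambda'}$ be arbitrary blocks for symmetrizable Kac-Moody algebras $\fg$ and $\fg'$. Suppose there are a bijection $\Lambda\to\Lambda'$, $\nu\mapsto\nu'$, and a linear isomorphism $\iota\colon\langle\Lambda\rangle\to\langle\Lambda'\rangle$ with the following properties.
\begin{enumerate}
\item $m(\nu,\mu)=m(\nu',\mu')$ for all $\nu,\mu\in\Lambda$.
\item For each edge, $\iota(\nu-\mu)$ is a positive multiple of $\nu'-\mu'$.
\item An edge is real if and only if its image is real.
\end{enumerate}
Then there is an equivalence $\CO_\Lambda\cong\CO'_{\Lambda'}$ that maps $M(\nu)$ to $M'(\nu')$ and $L(\nu)$ to $L'(\nu')$.
\end{theorem}

The proof occupies the rest of this section. Primes refer to $\fg'$.

\subsection{Gluing}
For a positive $\alpha\in\Delta(\Lambda)$, $\iota\alpha$ is a positive multiple of a positive root $\alpha'\in\Delta(\Lambda')$. The reflection $s_\alpha$ exchanges the ends of the edges parallel to $\alpha$ and fixes the other points of $\Lambda$. Hence $(s_\alpha\nu)'=s_{\alpha'}\nu'$. If $\beta$ is the difference along an edge not parallel to $\alpha$, then $\iota s_\alpha\beta$ and $s_{\alpha'}\iota\beta$ are proportional and both congruent to $\iota\beta$ modulo $\alpha'$, so they are equal. Thus $\iota s_\alpha=s_{\alpha'}\iota$, and $\iota$ identifies the Coxeter groups $\CW(\Lambda)$ and $\CW(\Lambda')$. It also preserves antidominance of edges.

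Let $Y$ be obtained by gluing $\fhd$ and $\fh'^\star$ along $\iota$. The group $\CW(\Lambda)$ acts on $Y$, and we deform both blocks over $R=\widehat S(Y)$. The lines at each prime correspond to each other. On an isotropic line the numbers $m$ determine the numbers $\mult(k\delta)$. So the two algebras $A$ agree after rescaling the $a_r^+$ by the constant $h_{\delta'}/h_\delta$.

A \emph{gluing datum} is a family $g=(g_\ell)$ of elements $g_\ell\in\CG_\ell$, with $g_\ell=1$ for real $\ell$. Placed between the frames of $\ell$ and $\ell'$, these elements give a marked equivalence $\Phi_\fp$ for each prime $\fp$ of height one. For a form $X$ over $R$ put
$$
\Phi X=\Phi_gX=\bigcap_\fp\Phi_\fp(X_\fp).
$$
At almost all $\fp$, the form $X$ agrees with a fixed direct sum of Verma modules. So $\Phi X$ has reflexive weight spaces and $(\Phi X)_\fp=\Phi_\fp(X_\fp)$. The functor $\Phi$ is therefore fully faithful. If $\Phi X$ has a Verma flag, then $\Phi$ respects the submodules $X_\Omega$ and the quotients $X/X_\Omega$, as one checks at each $\fp$. We say that $\Phi$ is \emph{exact on $I$} if it restricts to a marked equivalence $\CM_R(I)\to\CM'_R(I')$.

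\begin{lemma}\label{glue}
Let $I$ be finite and convex. The following are equivalent.
\begin{enumerate}
\item $\Phi$ is exact on $I$.
\item $\Phi$ maps each $P^I(\nu)$ to its counterpart for $\fg'$.
\item $\Phi$ maps each $N^I(\nu)$ to its counterpart for $\fg'$.
\item $\Phi$ is exact on every interval in $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (1) implies the rest. Under (2) or (3), $\Phi$ identifies the two quasi-hereditary algebras or their Ringel duals. So there is an exact equivalence that agrees with $\Phi$ on the projective or on the tilting objects. Using resolutions or coresolutions, we see that it agrees with the exact functor $\Phi_\fp$ at each $\fp$. Hence it is $\Phi$.

Assume (4) and let $\mu\in I$. The indecomposable tilting objects for $\{\nu\in I\mid\nu\succeq\mu\}$ are supported on intervals, so $\Phi$ is exact on this set. This gives (2) for $\mu$.
\end{proof}

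Call $I=[\mu,\nu]$ \emph{ready} if $\Phi$ is exact on all its proper subintervals. For such $I$ it is enough to test (2) on $P^I(\mu)$, or (3) on $N^I(\nu)$.

\subsection{Reflections}
For $w\in\CW(\Lambda)$ define $wg$ by $(wg)_{w\ell}=w(g_\ell)$, where $w$ acts on coefficients.

\begin{lemma}\label{reflect}
Let $s=s_\alpha$ with $\alpha\in\Pi(\Lambda)$, and let $I=[\mu,\nu]$ be ready for $g$ and for $sg$.
\begin{enumerate}
\item If $sg=g$, $s\nu\prec\nu$ and $\Phi$ is exact on $[\mu_-,\nu_-]$, then $\Phi$ is exact on $I$.
\item If $sg=g$, $s\mu\succ\mu$ and $\Phi$ is exact on $[\mu_+,\nu_+]$, then $\Phi$ is exact on $I$.
\item If $s$ fixes $\mu$ and $\nu$, and $\Phi_g$ is exact on $I$, then so is $\Phi_{sg}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Move both blocks so that $\alpha$ and $\alpha'$ are simple. We have $\Phi_{sg}\sigma=\sigma'\Phi_g$, and $\Phi\theta=\theta'\Phi$ if $sg=g$. At $\fp\neq(x)$ this follows from Proposition \ref{frames}, since there $\theta X=X\oplus\sigma X$. At $\fp=(x)$ every form is a sum of Verma modules and of modules $P_0$. These are preserved by $\Phi_\fp$, and \eqref{P0} and \eqref{thetaP0} apply.

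(1) Let $N=N^{[\mu_-,\nu_-]}(\nu_-)$. It is also tilting for $[\mu_-,\nu]$, which is $s$-stable by \eqref{lift}. Hence $\theta N$ and $\Phi\theta N=\theta'\Phi N$ are tilting objects. As $I$ is an upper set in $[\mu_-,\nu]$, $\Phi$ maps the tilting object $(\theta N)_I$ to the tilting object $(\theta'\Phi N)_{I'}$. Each contains its top Verma module once, so $\Phi$ maps $N^I(\nu)$ to its counterpart.

(2) Argue in the same way with $\theta P^{[\mu_+,\nu_+]}(\mu_+)$ and its quotient supported on the lower set $I\subset[\mu,\nu_+]$.

(3) The interval $I$ is $s$-stable. For $X=P^I(\mu)$, the projective object $\theta X$ contains $M_R(\mu)$ twice and has twice as many Verma factors as $X$. So $\theta X\cong X\oplus X$. Now $\sigma\theta X\cong\theta X$ gives $\sigma X\cong X$ by the Krull-Schmidt theorem. The same holds for $\fg'$, and hence $\Phi_{sg}X\cong\sigma'\Phi_gX\cong\Phi_gX$.
\end{proof}

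\subsection{Antidominant edges}
Let $e=(\nu,\mu)$ be an edge with antidominant difference $\beta$. It is necessarily imaginary. Let $\ell$ be its line and $\fp=(h_\beta)$, and use the notation of Section \ref{corner} for $I=[\mu,\nu]$ and $T=R$.

The frame identifies $\Hom(\bar E_\fp,E_\fp)$ with $\fa\otimes\kappa$, where $\fa$ is a matrix algebra or one of the $\fa_k$. For invertible $1+\xi$, let $g^\xi$ be obtained from $g$ by multiplying $g_\ell$ on the right by the lift of $1+\xi$. This changes nothing on shorter segments of $\ell$. The module $P_\fp$ is the sum of the corresponding projective object of the line and of an object supported on $I^\circ$. So the isomorphism $\psi\colon F_\fp\to F'_\fp$ induced by $\Phi_\fp$ is replaced by $\psi(1+\xi)$.

\begin{lemma}\label{edge}
Suppose that $I$ is ready, and let $L_e^\times$ be the set of $\xi$ for which $\Phi_{g^\xi}$ is exact on $I$. Then $L_e^\times\ne\emptyset$. Moreover, there is a coset $L_e$ of an $R$-submodule of $\fa\otimes\kappa$ such that $\psi(1+\xi)E\subset E'$ for $\xi\in L_e$, and $L_e^\times$ is the subset of $L_e$ on which equality holds.
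\end{lemma}
\begin{proof}
After moving, Theorem \ref{free} applies to both blocks. By Lemma \ref{glue}, $\Phi$ is exact on $I\setminus\mu$ and on $I\setminus\nu$. So we may identify $P'=\Phi P$, $G'=G$ and $F_0'=F_0$. Since $\Ext^2$ is free over $R/\fp$, the image $\bar G$ of $F$ in $G$ consists of the elements whose localization at $\fp$ comes from $F_\fp$. Hence $\bar G$ is also the image of $F'$.

An extension of $P$ by $M_R(\nu)$ splits uniquely over $K$, so it is determined by its localizations. Thus $F\subset\bigoplus_\fq F_\fq$, the sum being over the primes of height one. Let $\Psi_\xi\colon\bigoplus F_\fq\to\bigoplus F'_\fq$ be $\psi(1+\xi)$ at $\fp$, and let it be induced by $\Phi_\fq$ elsewhere. Since $P^I(\mu)$ is the universal extension of $P$ by copies of $M_R(\nu)$, we have $\xi\in L_e^\times$ if and only if $\Psi_\xi F=F'$.

For $u\in F$ choose $u'\in F'$ with the same image in $\bar G$. Then $u'-\Psi_0u$ lies in $E'_\fp$. Its class modulo $E'$ does not depend on $u'$ and vanishes for $u\in F_0$. We obtain a homomorphism $\bar E\to E'_\fp/E'$, and $\Psi_\xi F\subset F'$ holds exactly when $\psi\xi$ lifts it. As $\bar E$ is free over $R/\fp$, these $\xi$ form a coset $L_e$ of $\psi^{-1}\Hom(\bar E,E')$.

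For $\xi\in L_e$, the map $\Psi_\xi$ is the identity on $F_0$ and on $\bar G$. So if one of the maps $F\to F'$, $E\to E'$, $\bar E\to\bar E'$ is bijective, then all three are. Since $F'=\Psi_\xi F+E'$, the images of $\bar E$ and of $E'$ together span $\bar E'$. By varying $\xi$ in $L_e$ we can add to $\bar E\to\bar E'$ any map that factors through $E'$. The modules $\bar E$ and $\bar E'$ are free over $R/\fp$ of the same rank. So we can make this map bijective modulo $\fm$, and then it is bijective.
\end{proof}

\subsection{Admissible data}
Let $\ell$ be an imaginary line in the direction of a root $\beta$, and let $\beta'$ be a root in the direction of $\ell'$. Put $R_\ell=\widehat S(U_\beta+U_{\beta'})\subset R$, and let $\kappa_\ell$ be the fraction field of $R_\ell/h_\beta$. Call a parallel line $\tilde\ell$ a \emph{twin} of $\ell$ if there are $\nu\in\ell$ and $\tilde\nu\in\tilde\ell$ with
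$$
\tilde\nu-\nu\perp U_\beta,\qquad\tilde\nu'-\nu'\perp U_{\beta'} .
$$
This is a $\CW(\Lambda)$-invariant equivalence relation, and twins have the same group $\CG_\ell$. We call $g$ \emph{admissible} if it is $\CW(\Lambda)$-invariant, if it agrees on twins, and if each $g_\ell$ is defined over $\kappa_\ell$.

\begin{lemma}\label{product}
Let $g$ be admissible and $I=[\mu,\nu]$ ready. If $\nu-\mu$ is antidominant and $(\nu,\mu)$ is not an edge, then $\Phi$ is exact on $I$.
\end{lemma}
\begin{proof}
We may assume $\mu\neq\nu$. After moving, $\nu-\mu=\beta_1+\dots+\beta_r$ with $r\ge2$ and with $\beta_i\in\CK$ having mutually orthogonal supports. Each edge in $I$ is supported on one of these. So $I$ is the product of the intervals $I_i=[\nu-\beta_i,\nu]$, and each $(\nu,\nu-\beta_i)$ is an edge.

Two edges from different factors span a parallelogram, and by hypothesis (2) its image is a parallelogram. So the bijection respects the sum decomposition. A parallelogram whose vertices have equal norm is a rectangle. Hence the antidominant imaginary roots $\beta_i'=\nu'-(\nu-\beta_i)'$ are mutually orthogonal, and they are not proportional.

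Move $\beta_1'$ into $\CK$. For $i>1$ the support of $\beta_i'$ is connected and consists of simple roots orthogonal to $\beta_1'$. By Section \ref{imag} it cannot lie in the support of $\beta_1'$, so it is orthogonal to that support. Continuing, we move all $\beta_i'$ into $\CK$ with orthogonal supports. Thus $I'$ is the product of the $I_i'$ in the same way.

After Levi reduction, $P^I(\mu)$ is the exterior tensor product of the $P^{I_i}(\nu-\beta_i)$. At a prime of height one all tensor factors but at most one split into Verma modules, so the product becomes a sum of translates of a single factor. The translates of an imaginary line are twins, and their frames agree. Hence $\Phi$ commutes with the exterior product, and it maps $P^I(\mu)$ to its counterpart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the height of $[\mu,\nu]$ we mean $\hgt(\nu-\mu)$, measured in the original position of $\Lambda$. The datum $g=1$ is admissible. Suppose that $g$ is admissible and that $\Phi$ is exact on all intervals of height $<n$. Let $e=(\nu,\mu)$ be an edge with antidominant difference $\beta$ of height $n$, let $\ell$ be its line and $I=[\mu,\nu]$. We need three properties of $L_e^\times$.

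\emph{(a) $L_e^\times$ contains an element defined over $\kappa_\ell$.} Move $\beta$ and $\beta'=\nu'-\mu'$ into $\CK$. By Levi reduction, both categories on $I$ and all frames involved are defined over $R_\ell$. So are the elements $g_{\ell_1}$, because $R_{\ell_1}\subset R_\ell$ for each imaginary line $\ell_1$ with an edge in $I$. We can therefore carry out the proof of Lemma \ref{edge} over $R_\ell$.

\emph{(b) $L_{\tilde e}^\times=L_e^\times$ for an edge $\tilde e=(\tilde\nu,\tilde\mu)$ with difference $\beta$ on a twin of $\ell$.} Translation by $\tilde\nu-\nu$ and by $\tilde\nu'-\nu'$ identifies the intervals, and Levi reduction identifies their categories and frames. The two translations are compatible with the bijection. This follows by induction along chains of edges, since an edge is determined by its top, its direction and its number of steps on the line. Corresponding imaginary lines are twins, so the gluing data agree as well.

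\emph{(c) $w(L_e^\times)=L_{we}^\times$ if $w\in\CW(\Lambda)$ fixes $\beta$.} We may assume that $w=s$ is simple. Let $\xi\in L_e^\times$. If $s\nu=\nu$, apply Lemma \ref{reflect}(3) to $g^\xi$. Otherwise $s\ell\ne\ell$. Modify $g$ by $\xi$ on $\ell$ and by $s(\xi)$ on $s\ell$. The result is $s$-invariant, and Lemma \ref{reflect}(1) or (2) carries exactness from $I$ to $[s\mu,s\nu]$. In both cases $s(\xi)\in L_{se}^\times$.

Let $\Gamma\subset\CW(\Lambda)$ be the stabilizer of the twin class of $\ell$. It fixes $\beta$, and by Section \ref{imag} it acts on $\kappa_\ell$ through a finite group. Choose $\xi$ as in (a). By (b) and (c) its finitely many $\Gamma$-conjugates lie in $L_e^\times$, so their average $\bar\xi$ lies in $L_e$. Since $g_\ell$ is $\Gamma$-invariant, Lemma \ref{fibre} for both blocks shows that all conjugates induce the same isomorphism $E/\fm E\to E'/\fm E'$. The average induces it too. Hence $\bar\xi$ is a $\Gamma$-invariant element of $L_e^\times$.

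Choose $\bar\xi$ for one twin class in each $\CW(\Lambda)$-orbit of such classes. Modify $g$ by $w(\bar\xi)$ on all twins of $w\ell$, for all $w\in\CW(\Lambda)$. This is well defined, and the new datum is admissible. Nothing changes on intervals of height $<n$, because $\beta$ has minimal height in its orbit.

Now let $[\mu,\nu]$ be any interval of height $n$. If $\nu-\mu$ is antidominant, the new $\Phi$ is exact on it, by construction or by Lemma \ref{product}. Otherwise $(\nu,\alpha)>(\mu,\alpha)$ for some $\alpha\in\Pi(\Lambda)$. If $(\nu,\alpha)>0$, then $[\mu_-,\nu_-]$ has smaller height and Lemma \ref{reflect}(1) applies. If not, then $(\mu,\alpha)<0$, the interval $[\mu_+,\nu_+]$ has smaller height and Lemma \ref{reflect}(2) applies. This completes the induction.

A line with two points is modified at most once, and the modifications on an isotropic line converge in $\CG=\varprojlim\CG/\CG_k$. By Lemma \ref{glue} the limit datum gives a marked equivalence $\Phi\colon\CM_R(\Lambda)\to\CM'_R(\Lambda')$.

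Finally, let $\Sigma\subset\Lambda$ be a finitely generated lower set. The modules in $\CO_{R,\Lambda}$ whose simple subquotients have parameters in $\Sigma$ form a category with a generating set of small projective objects, namely the projective objects of $\CM_R(\Sigma)$. So $\Phi$ extends to equivalences between these categories, compatibly for varying $\Sigma$. Each finitely generated module lies in one of them, and each module is the union of its finitely generated submodules. We obtain an $R$-linear equivalence $\CO_{R,\Lambda}\cong\CO'_{R,\Lambda'}$. Its restriction to the objects killed by $\fm$ is the required equivalence.
\end{proof}

\section{An application}

Let $\fg$ be an untwisted affine algebra with finite root system $\bar\Delta$ and null root $\delta$. For $\nu$ at the critical level, that is $(\nu,\delta)=0$, put $\bar\Delta(\nu)=\{\alpha\in\bar\Delta\mid\langle\nu,\alpha^\vee\rangle\in\DZ\}$.

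\begin{theorem}\label{affine}
Let $\fg$ and $\fg'$ be untwisted affine algebras of the same rank, and let $\nu$ and $\nu'$ be at the critical level. Suppose there is an isomorphism of root systems $\bar\Delta(\nu)\to\bar\Delta'(\nu')$, $\alpha\mapsto\alpha'$, with $\langle\nu,\alpha^\vee\rangle=\langle\nu',\alpha'^\vee\rangle$. Then the unrestricted blocks of $\nu$ and $\nu'$ are equivalent.
\end{theorem}
\begin{proof}
Replacing $\nu'$ by a conjugate under the Weyl group of $\bar\Delta'(\nu')$, we may assume that the isomorphism preserves positive roots. Extend it linearly to a map $\iota$ with $\iota\delta=\delta'$. The integral real roots are the $\alpha+k\delta$ with $\alpha\in\bar\Delta(\nu)$, and their coroots take the same values on $\Lambda$ as $\alpha^\vee$. Hence $\nu+\gamma\mapsto\nu'+\iota\gamma$ is a bijection $\Lambda\to\Lambda'$ that matches the real edges. It also matches the imaginary edges and their multiplicities, since $\mult(k\delta)$ is the rank of $\bar\Delta$. Now apply Theorem \ref{main}.
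\end{proof}

For example, let $a$ and $b$ be integers with odd sum. Take a critical weight of $B_2^{(1)}$ with values $a,b$ on the coroots of the two positive short roots of $B_2$. Take a critical weight of $G_2^{(1)}$ with values $a,b$ on two orthogonal coroots of $G_2$. In both cases $\bar\Delta(\nu)$ has type $A_1\times A_1$, so the two blocks are equivalent.

Coincidences occur in indefinite type as well. Take a symmetric $4\times4$ generalized Cartan matrix without zero entries. Put $\beta_1=\alpha_1+\alpha_2$, $\beta_2=\alpha_3+\alpha_4$ and $c_{ij}=-(\beta_i,\beta_j)$, and assume $c_{11},c_{22}>2c_{12}$. Let $\nu$ be very general subject to the condition that $\nu$, $\nu-\beta_1$ and $\nu-\beta_1-\beta_2$ have equal norm. Every point of its component then has the form $\nu-x\beta_1-y\beta_2$ with
$$
c_{11}x(x-1)+c_{22}y(y-1)+2c_{12}(x-1)y=0 .
$$
The three given points are the only integer solutions. So the graph is a triangle of imaginary edges with multiplicities $1$, $1$ and $6$, and all these blocks are equivalent to each other.

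We do not claim a converse of Theorem \ref{main}, and we do not know whether its third hypothesis can be omitted.

\end{document}
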